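\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mat}{Mat}

\title{Independence of multiple polylogarithms\\ and of values of $G$-functions in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

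\begin{document}
\maketitle

\begin{abstract}
We extend the theorems of Bombieri and Andr\'e on values of $G$-functions to any number $d$ of variables, at complex and $p$-adic places. Suppose that $m$ linearly independent $G$-functions solve a first order system, and that $x$ is an algebraic point of large height within distance $H(x)^{-\theta}$ of the origin. Unless $x$ lies on a fixed hypersurface, the values at $x$ span a space of dimension at least $m\theta^d$. The exponent and the constant are optimal. It follows that, for every $\theta>0$, all algebraic relations of bounded degree at such points are accounted for by functional relations on finitely many subvarieties. We apply this to multiple polylogarithms whose parameters vary together with the point. The proof rests on Pad\'e-type approximants in an exterior power of the differential system.
\end{abstract}

\section{Introduction}

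Multiple polylogarithms are power series in several variables, yet the criteria for the linear independence of their values treat them as functions of one variable. Kawashima \cite{Kaw}, extending constructions of Sorokin, proved that the numbers
\begin{equation}\label{values}
1,\qquad \Li_{\boldsymbol s}(\alpha_{i_1}/\alpha_{i_2},\dots,\alpha_{i_{k-1}}/\alpha_{i_k},\alpha_{i_k}/\beta)\qquad(|\boldsymbol s|\le r,\ 1\le i_j\le d)
\end{equation}
are linearly independent over a number field when $\beta$ is large at one complex or $p$-adic place $v$. With $M=(d+1)^r-1$, his hypothesis forces
\[
h_v(\beta)>\frac{M}{M+1}\,h(\beta)\qquad\text{and}\qquad h(\beta)>M\,h(\boldsymbol\alpha).
\]
The point $x=\boldsymbol\alpha/\beta\in\A^d$ must therefore lie on a line through the origin whose height is very small compared with that of $x$. The criteria for classical polylogarithms in \cite{DHK} have the same shape.

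\medskip

The general theory behind such statements is that of Siegel's $G$-functions, developed by Galochkin, Bombieri \cite{Bom}, the Chudnovskys \cite{CC}, D\`ebes \cite{Deb} and Andr\'e \cite{And}. On a fixed curve it removes the first of the two restrictions. The second remains, because the constants depend on the curve. The one-variable theorem is still the tool used in higher-dimensional problems such as that of \cite{BBU}. The structure theory of $G$-functions in several variables is due to Andr\'e and Baldassarri \cite{AB} and to Di Vizio \cite{DV}. We know of no corresponding theorem on their values.

\medskip

Our purpose is to prove that theorem. The difficulty is that Pad\'e approximation loses strength as $d$ grows. With $m$ functions and coefficients of degree $n$, linear algebra gives a zero of order about $m^{1/d}n$. If the values span a space $E$ of dimension $\rho$, Siegel's criterion asks for order at least about $\rho n$. This gives only $\rho\gg m^{1/d}$, which for $d\ge2$ is far too weak to exclude a single relation.

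We replace $E$ by its Pl\"ucker point $s\in\bigwedge^\rho E$. This is one algebraic vector, so the product formula applies to it with no loss of a factor $\rho$. It satisfies $g(x)\wedge s=0$, where $g$ is the vector of $G$-functions. The key fact (Lemma~\ref{density}) is that the equation $g\wedge b=0$ cuts out a proportion at most $\rho/m$ of \emph{every} subspace of the exterior power that is defined over the field of rational functions. This yields approximants of order $(m/\rho)^{1/d}n$. We prove that they do not vanish by working at many points at once.

\medskip

The paper has two parts. The first establishes the optimal dimension inequality (Theorem~\ref{A}). The second restricts it to subvarieties and obtains a Siegel--Shidlovsky theorem in bounded degree (Theorem~\ref{B}). For the numbers \eqref{values}, this replaces both restrictions above by the single condition $\|x\|_v\le H(x)^{-\varepsilon}$, with $\varepsilon>0$ arbitrary, outside a fixed hypersurface (Theorem~\ref{C}). Such a hypersurface is unavoidable, as the double shuffle relations show.

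Several ideas are borrowed. The passage from a subspace to a vector in an exterior power is familiar from Schmidt's proof of the Subspace Theorem, and Lemma~\ref{density} is a semistability statement in the spirit of Faltings and W\"ustholz \cite{FW}. The use of many points to confine an exceptional set to a hypersurface goes back to Bombieri \cite{Bom70} and Waldschmidt \cite{Wal}.

\medskip

We do not obtain independence at every algebraic point, and our exceptional subvarieties are not effectively determined. Preprints of December 2026 \cite{OAI,Goel}, known to us only through \cite{Joint}, announce Grothendieck's period conjecture for mixed Tate motives. That statement is stronger than ours at an individual complex point, where it reduces all relations among the numbers \eqref{values} to motivic ones. It does not cover $p$-adic values or arbitrary $G$-functions, and it does not by itself say at which points motivic relations occur. We make no use of it.

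\section{Notation and main results}

Fix a number field $K\subset\overline\Q$ and variables $z=(z_1,\dots,z_d)$, and write $\partial_j=\partial/\partial z_j$. The letter $L$ always denotes a finite extension of $K$, of arbitrary degree. For a place $w$ of $L$, let $|\cdot|$ be the absolute value of $L_w$ extending the usual one on $\Q_w$, and put
\[
e_w=[L_w:\Q_w]/[L:\Q],\qquad |\cdot|_w=|\cdot|^{e_w}.
\]
For $x\in L^d\setminus\{0\}$ put $\|x\|_w=\max_j|x_j|_w$ and
\[
h_w(x)=\log\max\{1,\|x\|_w\},\qquad h(x)=\log H(x)=\sum_wh_w(x),\qquad \lambda_w(x)=-\log\|x\|_w .
\]
The product formula, applied to a nonzero coordinate, gives for every finite set $S$ of places
\begin{equation}\label{liouville}
\sum_{w\in S}\lambda_w(x)\le h(x).
\end{equation}
A finite family of algebraic numbers has \emph{size at most $B$} if it has a common denominator at most $B$ and all its conjugates have modulus at most $B$.

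\begin{definition}
A series $f=\sum a_\nu z^\nu\in K[[z]]$ has \emph{finite size} if, for some $C\ge1$ and all $k$, the family $(a_\nu)_{|\nu|\le k}$ has size at most $C^{k+1}$. It is a \emph{$G$-function} if moreover its partial derivatives of all orders span a finite-dimensional space over $K(z)$.
\end{definition}

The $G$-functions form a ring stable under the $\partial_j$. For a vector $g$ of $G$-functions with common constant $C$, put $R=\log 2C$. At every place, $g$ converges for $\max_j|z_j|<2e^{-R}$. So its value $g(x)_w$, with coordinates in $L_w$, is defined whenever $\lambda_w(x)\ge e_wR$.

\begin{theorem}\label{A}
Let $g_1,\dots,g_m\in K[[z]]$ be $G$-functions, linearly independent over $K(z)$, whose $K(z)$-span is stable under $\partial_1,\dots,\partial_d$. For every $\varepsilon>0$ there are a nonzero polynomial $\Phi\in K[z]$ and a constant $c$ with the following property.

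Let $x\in L^d$ satisfy $\Phi(x)\ne0$, and let $S$ be a finite set of places of $L$ with $\lambda_w(x)\ge e_wR$ for $w\in S$. Let $E\subset L^m$ be a subspace such that $g(x)_w\in E\otimes L_w$ for all $w\in S$. Then
\[
\sum_{w\in S}\bigl(\lambda_w(x)-e_wR\bigr)\le\Bigl(\Bigl(\frac{\dim E}{m}\Bigr)^{1/d}+\varepsilon\Bigr)h(x)+c .
\]
\end{theorem}

Fix $\theta>0$, and take $S=\{w\}$ and $\varepsilon$ small. The theorem then says that, for $x$ of large height outside a hypersurface,
\[
\lambda_w(x)\ge\theta\,h(x)\quad\Longrightarrow\quad\dim_L\bigl(Lg_1(x)_w+\dots+Lg_m(x)_w\bigr)\ge m\,\theta^d .
\]
For $d=1$ this is the inequality of Bombieri and D\`ebes, without its explicit error term. Example~\ref{sharp} shows that it is optimal for every $d$.

To state the second result, let $f=(f_1,\dots,f_m)$ be any $G$-functions in $K[[z]]$. Let $X\subset\A^d$ be an irreducible closed $K$-subvariety, and let $x\in X(L)$ be a smooth point near which $f$ converges $w$-adically. Then $f$ has an image in the completed local ring of $X_{L_w}$ at $x$. The polynomials $Q\in K[z,Y]$ with $Q(z,f)=0$ in this ring are the \emph{functional relations on $X$ at $x$}. They define an irreducible variety $\Gamma\subset X\times\A^m$. We write $\Gamma_x\subset\A^m$ for its fibre over $x$, and
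\[
\mu=\dim\Gamma-\dim X
\]
for the transcendence degree of $f$ along $X$. The degree of a closed set means the sum of the degrees of its irreducible components over $\overline\Q$.

\begin{theorem}\label{B}
Let $\varepsilon>0$ and $\delta\ge1$. There are a constant $h_0$ and a finite set $\mathcal X$ of irreducible closed $K$-subvarieties of $\A^d$, of positive dimension and passing through the origin, with the following property. Let $x\in L^d$ and let $w$ be a place of $L$ with
\begin{equation}\label{close}
h(x)\ge h_0,\qquad\lambda_w(x)\ge\varepsilon\,h(x).
\end{equation}
Then $x$ is a smooth point of some $X\in\mathcal X$ such that, for the corresponding $\Gamma$ and $\mu$,
\begin{equation}\label{concl}
\dim(Z\cap\Gamma_x)=\dim\Gamma_x=\mu
\end{equation}
for every closed set $Z\subset\A^m$ of degree at most $\delta$ that is defined over $L$ and contains $f(x)_w$.
\end{theorem}

In other words, each such $Z$ contains a whole component of the variety cut out by the specialized functional relations. In particular, suppose that $f_1,\dots,f_m$ are algebraically independent over $K(z)$. Then their values at the points \eqref{close} satisfy no relation of degree at most $\delta$ over $L$, unless $x$ lies on a fixed hypersurface.

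We turn to multiple polylogarithms. For positive integers $\boldsymbol s=(s_1,\dots,s_k)$, with $|\boldsymbol s|=\sum s_j$, and for $\boldsymbol i\in\{1,\dots,d\}^k$, put
\[
f_{\boldsymbol s,\boldsymbol i}(z)=\Li_{\boldsymbol s}\Bigl(\frac{z_{i_1}}{z_{i_2}},\dots,\frac{z_{i_{k-1}}}{z_{i_k}},z_{i_k}\Bigr)
=\sum_{0<n_1<\dots<n_k}\frac{z_{i_1}^{n_1}z_{i_2}^{n_2-n_1}\cdots z_{i_k}^{n_k-n_{k-1}}}{n_1^{s_1}\cdots n_k^{s_k}}.
\]
Together with $1$, their values at $x=\boldsymbol\alpha/\beta$ are the numbers \eqref{values}. A point is \emph{admissible} if its coordinates are nonzero and distinct.

\begin{theorem}\label{C}
Let $d,r\ge1$ and $\varepsilon>0$. There are constants $h_0,N_0$ and a nonzero $\Phi\in\Z[z]$, depending only on $d,r,\varepsilon$, with the following property. Call an admissible $x\in\overline\Q^{\,d}$ \emph{exceptional} if, for some number field $L$ containing its coordinates and some place $w$ of $L$ satisfying \eqref{close}, the $(d+1)^r$ numbers
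\[
1,\qquad f_{\boldsymbol s,\boldsymbol i}(x)_w\quad(|\boldsymbol s|\le r)
\]
are linearly dependent over $L$. Then
\begin{enumerate}
\item[\rm(i)] every exceptional point satisfies $\Phi(x)=0$;
\item[\rm(ii)] every line through the origin contains at most $N_0$ exceptional points.
\end{enumerate}
\end{theorem}

By (ii), the number of exceptional $\beta$ is bounded independently of $\boldsymbol\alpha$, of the number field and of the place. The proof shows that the same statement holds for the distinct products $\Li_{s_1}(x_{i_1})\cdots\Li_{s_k}(x_{i_k})$ of total weight at most $r$, which are the subject of \cite[Corollary 2.3]{Kaw}.

\medskip

\noindent\textbf{Outline.} Section~\ref{s:ext} introduces the exterior power of the system and proves the key lemma. The approximants are constructed in Section~\ref{s:pade}, and their non-vanishing is proved in Section~\ref{s:nonv}. Section~\ref{s:est} contains the estimates and completes the proof of Theorem~\ref{A}. Theorems~\ref{B} and~\ref{C} are proved in Sections~\ref{s:sub} and~\ref{s:poly}. The appendix gives two examples showing the limits of the statements.

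\section{Exterior powers of a differential system}\label{s:ext}

Until the end of Section~\ref{s:est}, $g={}^t(g_1,\dots,g_m)$ is as in Theorem~\ref{A}. Define $A_\nu\in\Mat_m(K(z))$ by $\partial^\nu g/\nu!=A_\nu g$. Write $A_j$ for the matrix belonging to $\partial_j$, and let $q\in\mathcal O_K[z]$ be a common denominator of $A_1,\dots,A_d$. The system $\partial_jy=A_jy$ is integrable because the $g_i$ are linearly independent. At a point $x$ with $q(x)\ne0$, its fundamental matrix is $U(x,z-x)$, where
\[
U(z,t)=\sum_\nu A_\nu(z)t^\nu .
\]
We use Chudnovsky's theorem in several variables, due to Di Vizio \cite{DV}. It says that a differential module generated by $G$-functions has finite size, which amounts to the following.

\begin{theorem}\label{DV}
There are constants $c_0\ge\deg q$ and $C_0$ such that each $q^{|\nu|}A_\nu$ has polynomial entries of degree at most $c_0|\nu|$, and the coefficients of all these matrices with $|\nu|\le k$ form a family of size at most $C_0^{k+1}$.
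\end{theorem}

The substance is the bound for the denominators. The bounds for the degrees and the conjugates follow from the recursion for the $A_\nu$.

Fix $1\le\rho<m$, put $N=\binom m\rho$, and identify $\bigwedge^\rho K^m$ with $K^N$. Let $\partial_j\omega=B_j\omega$ be the induced system, whose fundamental matrix is $\bigwedge^\rho U$. On rows $P$ and columns $b$ of length $N$ put
\[
\nabla_jP=\partial_jP+PB_j,\qquad\nabla_jb=\partial_jb-B_jb,
\]
so that
\begin{equation}\label{leibniz}
\partial_j(Pb)=(\nabla_jP)b+P(\nabla_jb).
\end{equation}
For a row $P\in K[z]^N$ put $P_\nu=q^{|\nu|}\nabla^\nu P/\nu!$. This is $q^{|\nu|}$ times the coefficient of $t^\nu$ in $P(z+t)\bigwedge^\rho U(z,t)$. By Theorem~\ref{DV},
\begin{equation}\label{degree}
P_\nu\in K[z]^N,\qquad\deg P_\nu\le\deg P+c_0|\nu| .
\end{equation}
For the same reason, if $\deg P\le n$ and $P$ has size $e^{O(n)}$, then the $P_\nu$ with $|\nu|\le n$ have size $e^{O(n)}$.

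\begin{lemma}\label{density}
Let $F\subset\F$ be fields of characteristic $0$, and let $y\in\F^m$ have coordinates linearly independent over $F$. For every subspace $\cU\subset\bigwedge^\rho F^m$,
\[
\dim_\F\{b\in\cU\otimes\F:\ y\wedge b=0\}\le\frac\rho m\dim_F\cU .
\]
\end{lemma}

\begin{proof}
Let $\beta$ be the left side, and let $\Omega$ be an algebraic closure of $\F$. The span of the vectors $\sigma y$, for $\sigma\in\mathrm{Aut}(\Omega/F)$, is stable under this group. Its reduced echelon basis is therefore defined over $F$. As $y$ satisfies no linear equation over $F$, the span is $\Omega^m$. So $\Omega^m$ has a basis $y_1,\dots,y_m$ made of conjugates of $y$. Since $\cU$ is defined over $F$, each space $\cU_j=\{b\in\cU\otimes\Omega:y_j\wedge b=0\}$ has dimension $\beta$.

The products of the $y_j$ give a basis of $\bigwedge^\rho\Omega^m$ indexed by the $\rho$-element subsets of $\{1,\dots,m\}$. Order these subsets totally, and call the largest subset occurring in a nonzero vector its leading set. The number of leading sets of a subspace equals its dimension. A vector killed by $y_j\wedge$ involves only subsets containing $j$. Hence each $j$ belongs to at least $\beta$ of the $\dim\cU$ leading sets of $\cU\otimes\Omega$. Counting incidences gives $m\beta\le\rho\dim\cU$.
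\end{proof}

\section{Pad\'e-type approximants in the exterior power}\label{s:pade}

\begin{definition}
A \emph{generic family} of rank $\rho$ is a sequence $(L_i,x_i,S_i,E_i)_{i\ge1}$ of data $(L,x,S,E)$ as in Theorem~\ref{A}, with $q(x_i)\ne0$, $S_i\ne\emptyset$ and $\dim E_i=\rho$, such that each hypersurface over $\overline\Q$ contains $x_i$ for only finitely many $i$.
\end{definition}

Fix such a family. Let $s_i\in L_i^N$ span the line $\bigwedge^\rho E_i$, and let $\omega_i\in L_i[[z-x_i]]^N$ be the formal solution of the exterior system with $\omega_i(x_i)=s_i$. The space of rows
\[
\cN_i=\{P\in K(z)^N:\ P\omega_i=0\}
\]
is a proper subspace of $K(z)^N$, stable under the $\nabla_j$. Choose an infinite set $I$ of indices for which $\cN=\bigcap_{i\in I}\cN_i$ has maximal dimension. Then
\begin{equation}\label{blocks}
\text{every infinite subset of $I$ contains a finite set $J$ with }\bigcap_{i\in J}\cN_i=\cN .
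\end{equation}
Let $\cU\ne0$ be the space of columns in $K(z)^N$ orthogonal to $\cN$. Put $\F=K(z,g)$ and
\[
\cB=\{b\in\cU\otimes\F:\ g\wedge b=0\},\qquad\cB_0=\cB\cap K[z,g]^N .
\]
By \eqref{leibniz}, $\cU$ is stable under the $\nabla_j$. So is $\cB$, because $g$ is a solution. Hence $\cB_0$ is stable under the operators $q\nabla_j$. Also $\cB_0$ spans $\cB$ over $\F$.

\begin{lemma}\label{span}
For $i\in I$ and $w\in S_i$, the vector $s_i$ is an $L_{i,w}$-linear combination of finitely many values $b(x_i)_w$ with $b\in\cB_0$.
\end{lemma}

\begin{proof}
By the identity theorem, Taylor expansion at $x_i$ embeds the differential field $\F$ in the fraction field $\F'$ of $L_{i,w}[[z-x_i]]$. The vector $g\wedge\omega_i$ solves the $(\rho+1)$th exterior system. It vanishes at $x_i$ because $g(x_i)_w\in E_i\otimes L_{i,w}$, so it vanishes identically. As $\omega_i$ is also orthogonal to $\cN$, it lies in $\cB\otimes\F'$.

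Let $\ell$ be a constant row killing all the values $b(x_i)_w$. Let $\hat\ell$ be the formal row with $\nabla_j\hat\ell=0$ for all $j$ and $\hat\ell(x_i)=\ell$. The series $\hat\ell b$, for $b\in\cB_0$, vanish at $x_i$, and by \eqref{leibniz} they form a set stable under the $q\partial_j$. Since $q(x_i)\neq0$, they are all zero. Thus $\hat\ell$ kills $\cB\otimes\F'$, and $\ell s_i=0$.
\end{proof}

\begin{proposition}\label{pade}
Let $0<\tau<(m/\rho)^{1/d}$. There are constants $C_1,\kappa$ such that, for every large $n$, there is a row $P\in K[z]^N\setminus\cN$ of degree at most $n$ with the following properties for $|\nu|\le n$:
\begin{enumerate}
\item[\rm(i)] $P_\nu$ has size at most $C_1^n$;
\item[\rm(ii)] $\ord_0(P_\nu b)\ge\tau n-\kappa-|\nu|$ for every $b\in\cB_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $u=\dim\cU$, and let $b_1,\dots,b_\beta\in\cB_0$ be a basis of $\cB$. Lemmas~\ref{span} and~\ref{density} give $1\le\beta\le\rho u/m$. Choose $u$ standard basis rows spanning a complement of $\cN$. We look for $P$ as a nonzero combination of them, with coefficients in $\mathcal O_K[z]$ of degree at most $n$, such that
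\[
\ord_0(Pb_l)\ge\tau n\qquad(1\le l\le\beta).
\]
There are $(u+o(1))n^d/d!$ unknowns and $(\beta\tau^d+o(1))n^d/d!$ equations, and $\beta\tau^d<u$. The entries of the $b_l$ have finite size, so the equations have size $e^{O(n)}$. Siegel's lemma gives a solution $P$ of size $e^{O(n)}$. It is not in $\cN$, and (i) follows from the remark after \eqref{degree}.

Let $D$ be a nonzero $\beta\times\beta$ minor of $(b_1,\dots,b_\beta)$, and put $\kappa=\ord_0D$. For $b\in\cB_0$, Cramer's rule writes $Db$ as a combination of the $b_l$ with coefficients in $K[z,g]$. This gives (ii) for $\nu=0$. If $\nu'$ is obtained from $\nu$ by increasing $\nu_j$ by one, then
\[
(\nu_j+1)P_{\nu'}b=q\,\partial_j(P_\nu b)-P_\nu(q\nabla_jb)-|\nu|(\partial_jq)P_\nu b .
\]
Since $q\nabla_jb\in\cB_0$, assertion (ii) follows by induction on $|\nu|$.
\end{proof}

\section{Non-vanishing of the approximants}\label{s:nonv}

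We keep the notation of Section~\ref{s:pade}. We need the following inequality of Waldschmidt and Skoda (see \cite[\S7.5]{Wal}, and \cite{EV} for an algebraic proof).

\begin{theorem}\label{WS}
Let $\Sigma\subset\C^d$ be a finite set lying on no hypersurface of degree at most $\Omega$. A nonzero polynomial vanishing to order at least $k$ at every point of $\Sigma$ has degree at least $k\Omega/d$.
\end{theorem}

\begin{lemma}\label{wronskian}
Let $P\in K[z]^N$ be a nonzero row of degree at most $n$. There is a nonzero $\Delta\in K[z]$ of degree at most $N(n+c_0N)$ such that, for every $i$ with $P\omega_i\ne0$,
\[
\ord_{x_i}(P\omega_i)\le\ord_{x_i}\Delta+N .
\]
\end{lemma}

\begin{proof}
Let $t$ be the rank over $K(z)$ of the rows $\nabla^\nu P$. The span of those with $|\nu|\le j$ grows strictly with $j$ until it becomes stable. So there are $t$ independent rows $P_\nu$ with $|\nu|<N$. Let $\mathbf P$ be the matrix they form, and let $\Delta$ be a nonzero $t\times t$ minor of $\mathbf P$. The degree bound follows from \eqref{degree}.

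Let $\mathbf U\in\mathrm{GL}_N(L_i[[z-x_i]])$ be a fundamental matrix of the exterior system. We have $\partial^\nu(P\mathbf U)=(\nabla^\nu P)\mathbf U$. By the generalized Wronskian criterion, the entries of $P\mathbf U$ therefore span a space of dimension $t$ over $L_i$. As $P\omega_i\ne0$, we may choose $\mathbf U$ so that its first column is $\omega_i$ and the last $N-t$ entries of $P\mathbf U$ are zero. Then $\mathbf P\mathbf U=(\mathbf W\mid0)$, where $\mathbf W$ is a $t\times t$ matrix of power series whose first column has order at least $\ord_{x_i}(P\omega_i)-N$. Now $\mathbf P$ is $\mathbf W$ times the first $t$ rows of $\mathbf U^{-1}$. Hence $\det\mathbf W$ divides $\Delta$ in $L_i[[z-x_i]]$.
\end{proof}

\begin{proposition}\label{nonvanishing}
Let $\eta>0$ and let $I'\subset I$ be infinite. There is a finite set $J\subset I'$ such that the following holds for all large $n$. For every $P\in K[z]^N\setminus\cN$ of degree at most $n$, there are $i\in J$ and $\nu$ with
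\[
|\nu|\le\eta n,\qquad P_\nu(x_i)s_i\ne0 .
\]
\end{proposition}

\begin{proof}
Fix an integer $\Omega>dN/\eta$ and put $H=\binom{\Omega+d}d$. We construct finite sets $J_1,\dots,J_H\subset I'$ such that
\begin{enumerate}
\item[(a)] $\bigcap_{i\in J_l}\cN_i=\cN$ for each $l$;
\item[(b)] for every choice of $i_1\in J_1,\dots,i_l\in J_l$, the points $x_{i_1},\dots,x_{i_l}$ impose independent conditions on the polynomials of degree at most $\Omega$.
\end{enumerate}
Suppose that $J_1,\dots,J_l$ are constructed, with $0\le l<H$. For each of the finitely many choices in (b), take a nonzero polynomial over $\overline\Q$ of degree at most $\Omega$ vanishing at the chosen points. As the family is generic, there are infinitely many $i\in I'$ such that none of these polynomials vanishes at $x_i$. By \eqref{blocks} we can choose $J_{l+1}$ among these indices so that (a) holds. Then (b) holds too. Let $J$ be the union of the $J_l$.

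Let $P\notin\cN$. By (a), each $J_l$ contains an index $i_l$ with $P\omega_{i_l}\ne0$. By (b), the points $x_{i_1},\dots,x_{i_H}$ lie on no hypersurface of degree at most $\Omega$. Apply Theorem~\ref{WS} to the polynomial $\Delta$ of Lemma~\ref{wronskian}. For one of these indices $i$, and for $n$ large, we get
\[
\ord_{x_i}(P\omega_i)\le\frac{dN(n+c_0N)}\Omega+N\le\eta n .
\]
Finally, $P_\nu(x_i)s_i$ is $q(x_i)^{|\nu|}$ times the coefficient of $(z-x_i)^\nu$ in $P\omega_i$.
\end{proof}

\section{Estimates and proof of Theorem~\ref{A}}\label{s:est}

For a generic family put $\Lambda_i=\sum_{w\in S_i}(\lambda_w(x_i)-e_wR)$.

\begin{proposition}\label{estimate}
Let a generic family of rank $\rho$ be given, with $1\le\rho<m$, and let $0<\eta<1<\tau<(m/\rho)^{1/d}$. There is a constant $C_2$ such that, for infinitely many $i$,
\begin{equation}\label{final}
(\tau-\eta)\Lambda_i\le(1+c_0\eta)h(x_i)+C_2 .
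\end{equation}
\end{proposition}

\begin{proof}
For large $n$ let $P$ be given by Proposition~\ref{pade}. For a place $w$ of a finite extension of $K$, let $H_w(P_\nu)$ be the $e_w$th power of the sum (if $w\mid\infty$) or of the maximum (if $w\nmid\infty$) of the absolute values of the coefficients of $P_\nu$. By Proposition~\ref{pade}(i) and \eqref{degree}, there is a constant $C_2$, independent of $n$ and of the extension, with
\[
\sum_w\log\max\{1,H_w(P_\nu)\}\le C_2n\qquad(|\nu|\le n).
\]
It is enough to find an index satisfying \eqref{final} in every infinite subset $I'$ of $I$.

Let $J\subset I'$ be given by Proposition~\ref{nonvanishing}. As $J$ is finite, there is a fixed $i\in J$ such that, for infinitely many $n$, we have
\[
\xi=P_\nu(x_i)s_i\in L_i^\times\qquad\text{for some }|\nu|\le\eta n.
\]
Below, $O(1)$ may depend on $i$ but not on $n$. For $w\notin S_i$, \eqref{degree} gives
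\[
\log|\xi|_w\le\log H_w(P_\nu)+(1+c_0\eta)n\,h_w(x_i)+h_w(s_i).
\]
Now let $w\in S_i$. By Lemma~\ref{span}, $\xi$ is a linear combination of values $(P_\nu b)(x_i)_w$, in which the coefficients and the columns $b\in\cB_0$ do not depend on $n$. Each $b$ is bounded on the closed polydisc of radius $e^{-R}\le1$. The Schwarz lemma on this polydisc and Proposition~\ref{pade}(ii) give
\[
\log|\xi|_w\le\log H_w(P_\nu)-\bigl((\tau-\eta)n-\kappa\bigr)\bigl(\lambda_w(x_i)-e_wR\bigr)+O(1).
\]
By the product formula,
\[
0\le C_2n+(1+c_0\eta)n\,h(x_i)-(\tau-\eta)n\Lambda_i+O(1).
\]
Dividing by $n$ and letting $n\to\infty$ gives \eqref{final}.
\end{proof}

The height of $E_i$, over which we have no control, enters only the term $O(1)$.

\begin{proof}[\textbf{Proof of Theorem~\ref{A}}]
Suppose that the theorem fails for some $\varepsilon$. List the nonzero elements of $K[z]$ as $\Phi_1,\Phi_2,\dots$. For each $i$ choose a counterexample $(L_i,x_i,S_i,E_i)$ for $\Phi=qz_1\Phi_1\cdots\Phi_i$ and $c=i$. Every hypersurface over $\overline\Q$ lies in one over $K$, and so contains only finitely many $x_i$. The sets $S_i$ are nonempty, and $h(x_i)\to\infty$ by \eqref{liouville}. Passing to a subsequence, we may assume that $\dim E_i=\rho$ is constant. Then
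\[
\Lambda_i>\theta\,h(x_i),\qquad\text{where }\theta=(\rho/m)^{1/d}+\varepsilon .
\]
By \eqref{liouville}, $\theta<1$, so $\rho<m$. Also $\rho\ge1$, since the nonzero solution $g$ cannot vanish at a point where $q\ne0$. Thus we have a generic family.

Choose $\tau$ with $1/\theta<\tau<(m/\rho)^{1/d}$, and then $\eta\in(0,1)$ with $(\tau-\eta)\theta>1+c_0\eta$. Proposition~\ref{estimate} bounds $h(x_i)$ for infinitely many $i$, which is a contradiction.
\end{proof}

\section{Restriction to subvarieties and proof of Theorem~\ref{B}}\label{s:sub}

A subvariety may be singular at the origin, and it may lie in the singular locus of the system. The next lemma deals with both difficulties. In it we write $z'=(z_1,\dots,z_{d-1})$.

\begin{lemma}\label{division}
Let $\Psi\in K[z]$ be irreducible and monic in $z_d$, with $\Psi(0)=0$, and let $f\in K[[z]]$ be a $G$-function. There are $G$-functions $\varphi_0,\dots,\varphi_{k-1}\in K[[z']]$ and a number $r_0>0$ such that
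\[
f(x)=\sum_{l<k}\varphi_l(x')x_d^{\,l}
\]
for every place $w$ and every $x\in L_w^d$ with $\Psi(x)=0$ and $\max_j|x_j|\le r_0$.
\end{lemma}

\begin{proof}
By Weierstrass preparation, $\Psi=WV$, where $W=z_d^k+a_1z_d^{k-1}+\dots+a_k$ with $a_l\in K[[z']]$, $a_l(0)=0$, and where $V(0)\ne0$. The $a_l$ and $V$ are algebraic series, so they have finite size by Eisenstein's theorem. Division by $W$ gives
\[
z_d^{\,j}\equiv\sum_{l<k}R_{j,l}(a_1,\dots,a_k)z_d^{\,l}\pmod W .
\]
By induction on $j$, the polynomial $R_{j,l}$ has integer coefficients whose absolute values add up to at most $2^j$, and its monomials have degrees between $(j-k)/k$ and $j$. Write $f=\sum_jf^{[j]}(z')z_d^{\,j}$ and put
\[
\varphi_l=\sum_jf^{[j]}\,R_{j,l}(a_1,\dots,a_k).
\]
Then $f\equiv\sum_l\varphi_lz_d^{\,l}\pmod W$.

The coefficients of $\varphi_l$ of degree at most $n$ involve only $j\le k(n+1)$. There is a positive integer $e$ such that the $a_l(ez')$ have integral coefficients, and all conjugates of the $a_l$ are bounded by $1$ on some complex polydisc. With Cauchy's inequality, this shows that $\varphi_l$ has finite size. On a small polydisc, whose radius does not depend on the place, $V$ has no zero and the above double series converge absolutely. This gives the stated identity.

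It remains to show that the derivatives of $\varphi_l$ span a finite-dimensional space. The derivations $\partial_1,\dots,\partial_{d-1}$ extend uniquely to an algebraic closure of $\mathrm{Frac}\,K[[z']]$. Let $\mathcal D$ be the set of its elements that lie in a finite-dimensional $K(z')$-space stable under these derivations. It is a ring containing all elements algebraic over $K(z')$. The roots $t_1,\dots,t_k$ of $W$ are distinct and algebraic over $K(z')$. By Vandermonde's formula it is enough to show that $\sum_l\varphi_lt^l\in\mathcal D$ for each root $t$.

Let $\mathfrak p\subset K[[z]]$ be the prime ideal generated by the irreducible factor of $W$ with root $t$, and let $\mathcal O=K[[z]]_{\mathfrak p}$. We have $\mathfrak p\cap K[z]=(\Psi)$. Since $\Psi$ is separable in $z_d$, it is a uniformizer of $\mathcal O$, and $\partial_d\Psi$ is a unit. Let $\mathcal M$ be the $K(z)$-span of $f$ and its derivatives, and let $\overline{\mathcal M}$ be the image of $\mathcal M\cap\mathcal O$ in the residue field of $\mathcal O$.

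Elements of $\mathcal M\cap\mathcal O$ whose images are independent over $K(z')(t)$ are independent over $K(z)$. Indeed, a relation can be scaled to have polynomial coefficients not all divisible by $\Psi$. So $\overline{\mathcal M}$ has finite dimension over $K(z')$. For $j<d$, the derivation $\partial_j-(\partial_j\Psi/\partial_d\Psi)\partial_d$ preserves $\mathcal M$ and $\mathcal O$ and kills $\Psi$. It induces $\partial_j$ on the residue field. Hence $\overline{\mathcal M}\subset\mathcal D$, and $\overline{\mathcal M}$ contains the image $\sum_l\varphi_lt^l$ of $f$.
\end{proof}

We use two standard bounds. The degree of an intersection of closed sets in affine space is at most the product of their degrees \cite{Hei}. On a closed set of degree $\delta$ and dimension $t$, the polynomials of degree at most $D$ restrict to a space of dimension at most $\delta\binom{D+t}t$ \cite{Cha}.

\begin{proposition}\label{oneX}
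Let $f,\varepsilon,\delta$ be as in Theorem~$\ref{B}$, and let $X\subset\A^d$ be an irreducible closed $K$-subvariety of dimension $e\ge1$ through the origin. There are a proper closed $K$-subset $X'\subset X$ and a constant $h_0$ such that every $x\in(X\setminus X')(L)$ satisfying \eqref{close} is a smooth point of $X$ at which \eqref{concl} holds for all $Z$ as in Theorem~$\ref{B}$.
\end{proposition}

\begin{proof}
A linear change of coordinates over $K$ alters $h$ and $\lambda_w$ by bounded amounts. After decreasing $\varepsilon$, we may therefore assume that the projection $\pi:X\to\A^e$ to the coordinates $y=(z_1,\dots,z_e)$ is finite. For $j=d,d-1,\dots,e+1$, apply Lemma~\ref{division} to the minimal polynomial of $z_j|_X$ over $K(y)$. We obtain a column $\varphi$ of $l$ $G$-functions in $K[[y]]$ and a polynomial matrix $T$ with
\[
f(z)=T(z)\varphi(\pi z)
\]
at all points of $X$ in a polydisc whose radius does not depend on the place. Adjoining derivatives, we may assume that the $K(y)$-span of the entries of $\varphi$ is stable under differentiation. Let $\mu'$ be the transcendence degree of $\varphi$ over $K(y)$, and let $\Gamma'\subset\A^e\times\A^l$ be the $K$-variety with generic point $(y,\varphi)$.

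Put into $X'$ the points where $\pi$ is not \'etale. At any other $x$ satisfying \eqref{close}, the completed local ring of $X_{L_w}$ is $L_w[[y-\pi x]]$. Let $\tilde\Gamma\subset X\times\A^l$ be the variety of functional relations of $\varphi\circ\pi$ on $X$ at $x$. By the identity theorem, $\tilde\Gamma$ maps finitely onto $\Gamma'$. So it has dimension $e+\mu'$, and it is one of the finitely many components of $X\times_{\A^e}\Gamma'$. The map $(z,Y)\mapsto(z,T(z)Y)$ sends $\tilde\Gamma$ dominantly to $\Gamma$. Thus only finitely many pairs $(\tilde\Gamma,\Gamma)$ occur.

For each pair, the points of $\tilde\Gamma$ where the fibre of this map has local dimension greater than $\mu'-\mu$ form a proper closed subset $\Theta$. Enlarge $X'$ so that, for all pairs and all $x\notin X'$,
\[
\dim\Gamma_x=\mu,\qquad\dim\Theta_x<\mu'.
\]
Suppose that \eqref{concl} fails at such an $x$, so that $\dim(Z\cap\Gamma_x)<\mu$. Then
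\[
Z'=\{Y\in\tilde\Gamma_x:\ T(x)Y\in Z\}
\]
has dimension less than $\mu'$. It is defined over $L$ and contains $\varphi(\pi x)_w$; in particular $\mu'\ge1$. Its degree is at most a constant $\delta'$ that does not depend on $x$, $L$, $w$ or $Z$.

Fix $D$ with $\delta'\mu'!/(D+1)\le(\varepsilon/4)^e$. Among the monomials of degree at most $D$ in $\varphi$, choose a basis $g_1,\dots,g_{m'}$ of their $K(y)$-span. This span is stable under differentiation, and
\[
m'\ge\binom{D+\mu'}{\mu'}\ge\frac{(D+1)^{\mu'}}{\mu'!}.
\]
Since $\varphi(\pi x)_w\in Z'$, the numbers $g_j(\pi x)_w$ span an $L$-space of dimension at most
\[
\delta'(D+1)^{\mu'-1}\le(\varepsilon/4)^em'.
\]
Apply Theorem~\ref{A} to $g$, in $e$ variables and with $\varepsilon/4$ in place of $\varepsilon$, and add the zeros of $\Phi\circ\pi$ to $X'$. For $h_0$ large we obtain
\[
\varepsilon h(x)\le\lambda_w(\pi x)\le\frac\varepsilon2h(\pi x)+c+R\le\frac\varepsilon2h(x)+c+R .
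\]
This is impossible if $h_0>2(c+R)/\varepsilon$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{B}}]
A finite set contains no point of large height. A closed set not containing the origin lies in the zero set of a polynomial with constant term $1$, so $\lambda_w$ is bounded above on it, uniformly in $w$. Neither kind of set contains a point satisfying \eqref{close} when $h_0$ is large.

Apply Proposition~\ref{oneX} to $X=\A^d$, then to each component of $X'$ that has positive dimension and contains the origin, and so on. The dimension drops at each step, so the process ends. Let $\mathcal X$ consist of the varieties used, and let $h_0$ be the largest constant met.
\end{proof}

\section{Multiple polylogarithms and proof of Theorem~\ref{C}}\label{s:poly}

Here $K=\Q$. Consider the forms $dt/t$ and $z_i\,dt/(1-z_it)$ for $1\le i\le d$, labelled by the letters $0$ and $i$. The series $f_{\boldsymbol s,\boldsymbol i}$ is the iterated integral over $[0,1]$ of the word $i_10^{s_1-1}\cdots i_k0^{s_k-1}$, the first letter being integrated first. Every nonempty word not beginning with $0$ occurs exactly once.

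The coefficients of $f_{\boldsymbol s,\boldsymbol i}$ of degree at most $n$ are polynomially bounded and have common denominator $\mathrm{lcm}(1,\dots,n)^{|\boldsymbol s|}$. Its partial derivatives are $\Q(z)$-linear combinations of $1$ and of functions of the same family of lower weight \cite[Theorem~2.1]{Gon}. So it is a $G$-function.

Order the letters so that $0$ is the largest. By Radford's theorem \cite{Rad}, the words not beginning with $0$ span, under the shuffle product, the polynomial algebra on the Lyndon words other than $0$. Let $\ell=(\ell_1,\dots,\ell_{\mu_0})$ be the functions attached to those of length at most $r$. Then $1$ and the $f_{\boldsymbol s,\boldsymbol i}$ with $|\boldsymbol s|\le r$ are obtained by substituting $\ell$ into linearly independent polynomials over $\Q$ of degree at most $r$. The same is true of the distinct products of classical polylogarithms of total weight at most $r$, since $i0^{s-1}$ is a Lyndon word. Consequently,
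\begin{equation}\label{hyper}
\text{if $x$ is exceptional, then $\ell(x)_w$ lies on a hypersurface of degree at most $r$ over $L$.}
\end{equation}

For an admissible point $y$ over a field $F$ of characteristic $0$, the series $1$ and $f_{\boldsymbol s,\boldsymbol i}(ty)$, of all weights, are linearly independent over $F(t)$ \cite[Proposition~7.1(ii)]{Kaw}. Hence the $\ell_j(ty)$ are algebraically independent over $F(t)$.

\begin{lemma}\label{cone}
Let $X\subset\A^d$ be an irreducible cone over $\Q$ with vertex $0$. Let $x\in X(L)$ be a smooth admissible point with $\lambda_w(x)>e_wR$, where $R$ is the constant attached to $\ell$. Then the variety of functional relations of $\ell$ on $X$ at $x$ is $X\times\A^{\mu_0}$.
\end{lemma}

\begin{proof}
Let $Q(z,Y)$ be a functional relation whose coefficients, as a polynomial in $Y$, do not all vanish on $X$. Then $Q(z,\ell(z))$ vanishes on a neighbourhood of $x$ in $X(L_w)$. Since $x$ is smooth, every such neighbourhood is Zariski dense in $X$. So there is an admissible $y\in X(L_w)$ near $x$ with $Q(y,\cdot)\ne0$. As $X$ is a cone, $Q(ty,\ell(ty))=0$ for $t$ near $1$, and hence identically as a power series in $t$. This contradicts the algebraic independence of the $\ell_j(ty)$ over $L_w(t)$.
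\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{C}}]
Let $X$ be an irreducible cone over $\Q$ of positive dimension, and apply Proposition~\ref{oneX} to $\ell$ with $\delta=r$. By Lemma~\ref{cone} we have $\mu=\mu_0$ at admissible points, so \eqref{concl} cannot hold for a hypersurface $Z$. By \eqref{hyper}, all exceptional points of $X$ of large height lie in $X'$. The case $X=\A^d$ gives (i).

For (ii), we show by Noetherian induction that every closed $\Q$-subset $X\subset\A^d$ has the following property: for suitable $h_0$ and $N_0$, each line through the origin contains at most $N_0$ exceptional points of $X$. We may assume that $X$ is irreducible of positive dimension. If $X$ is a cone, we pass to $X'$ by the preceding paragraph. If not, the lines through the origin contained in $X$ lie in a proper closed $\Q$-subset of $X$, to which the induction hypothesis applies. Every other line meets $X$ in at most $\deg X$ points. Taking $X=\A^d$ gives (ii).
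\end{proof}

\section{Appendix: two examples}

\begin{example}\label{sharp}
Let $k\ge2$, and let $\psi(t)=t+\cdots$ be the algebraic series with $\psi+\psi^k=t$. The $m=k^d$ series $\psi(z_1)^{j_1}\cdots\psi(z_d)^{j_d}$, with $0\le j_i<k$, satisfy the hypotheses of Theorem~\ref{A}. For a large prime $b$ and integers $1\le a_i\le\log b$, put
\[
x_i=a_i/b+(a_i/b)^k\qquad(1\le i\le d).
\]
These points are Zariski dense. The real values of the series at them are rational, so we may take $\dim E=1$. Moreover $h(x)=k\log b$ and $\lambda_\infty(x)\sim\log b$, so
\[
\lambda_\infty(x)/h(x)\longrightarrow1/k=(1/m)^{1/d}.
\]
Thus neither the exponent $1/d$ nor the coefficient of $(\dim E/m)^{1/d}$ in Theorem~\ref{A} can be improved.
\end{example}

\begin{example}
Let $d=3$, and let $X$ be the surface $z_3=z_1z_2$. Expanding $\Li_1(z_1)\Li_1(z_2)$ once as an iterated integral and once as a double series gives, on $X$,
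\[
f_{(1,1),(1,2)}+f_{(1,1),(2,1)}=f_{(1,1),(3,2)}+f_{(1,1),(3,1)}+f_{(2),(3)} .
\]
The points $(1/a,1/b,1/(ab))$, with integers $2\le a<b<2a$, are admissible, are Zariski dense in $X$, and satisfy $\lambda_\infty\ge h/3$. So for $r\ge2$ and $\varepsilon\le1/3$, the hypersurface in Theorem~\ref{C} must contain $X$, even though the three functions $\Li_1(z_i)$ are linearly independent on $X$.
\end{example}

\end{document}
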